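\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dv}{\operatorname{div}}

\title{Uniform boundedness of periodic points of polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polynomial automorphism of affine space is \emph{regular} if it shares no point of indeterminacy with its inverse. The basic examples are H\'enon maps. The \emph{uniform boundedness conjecture} for these maps predicts that the number of periodic points over a number field $K$ is bounded in terms of the dimension, the degree of the map and $[K:\Q]$.

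We deduce this conjecture, in every dimension, from Vojta's height inequality, a proof of which has just been released. From the same inequality we obtain a lower bound of Lang--Silverman type for canonical heights, and a uniform bound for the periods of all polynomial automorphisms of the plane.
\end{abstract}

\maketitle

In \cite{Sil94}, Silverman proved that a quadratic H\'enon map has finitely many periodic points over each number field. Denis \cite{Den95} and Marcello \cite{Mar00} extended this to regular automorphisms of affine space. By analogy with the conjecture of Morton and Silverman for endomorphisms of projective space \cite{MS94}, these finiteness theorems are expected to hold uniformly. We study this problem.

\subsection*{Conventions}
Varieties are integral and of characteristic $0$, and dense means Zariski dense. We write $h$ for the absolute logarithmic height. The height of $x\in\A^N(\Qb)$ is that of $(1:x)$, and the height of a polynomial map is that of its tuple of coefficients.

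\begin{definition*}
A polynomial automorphism $f$ of $\A^N$ of degree at least $2$ is \emph{regular} if the rational self-maps of $\PP^N$ defined by $f$ and $f^{-1}$ have disjoint indeterminacy loci \cite{Sib99}. For instance, the \emph{H\'enon maps} $(x,y)\mapsto(y,p(y)-\delta x)$, with $\deg p\ge2$ and $\delta\ne0$, are regular, and so are their compositions.
\end{definition*}

\begin{definition*}
Let $f$ be a regular automorphism over a number field $K$, and put $d_\pm=\deg f^{\pm1}$. Its \emph{canonical height} \cite{Kaw13} is
\[\hat h_f(x)=\limsup_{m\to\infty}\frac{h(f^m(x))}{d_+^m}+\limsup_{m\to\infty}\frac{h(f^{-m}(x))}{d_-^m}.\]
The \emph{minimal height} $h_{\min}(f/K)$ is the least height of a conjugate of $f$ by an affine transformation defined over $K$.
\end{definition*}

We are concerned with three statements. In the first two, $f$ is a regular automorphism of $\A^N$ of degree $d$ over a number field $K$ of degree at most $D$.

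\begin{description}
\itemsep0.3em
\item[Uniform boundedness conjecture] The number of periodic points of $f$ in $\A^N(K)$ is bounded in terms of $N$, $d$ and $D$.
\item[Lang--Silverman conjecture for automorphisms] There is a constant $c=c(N,d,D)>0$ such that
\[\hat h_f(x)\ge c\max\{1,h_{\min}(f/K)\}\]
for every $x\in\A^N(K)$ whose orbit $\{f^i(x)\}_{i\in\Z}$ is dense.
\item[Vojta's inequality] Let $Z$ be a smooth, projective, geometrically integral variety over a number field $k$, let $A$ be an ample divisor, and let $e\ge1$ and $\varepsilon>0$. Then
\[h_{K_Z}(P)\le\frac{\log|\operatorname{disc}k(P)|}{[k(P):\Q]}+\varepsilon h_A(P)+O(1)\]
for all points $P$ of degree at most $e$ outside a proper closed subset of $Z$. The closed subset and the implied constant may depend on all the data.
\end{description}

The last statement is the case of the empty divisor in Vojta's conjecture \cite{Voj98}. A proof of that conjecture was released by OpenAI in December 2026 \cite[Theorem A]{OAI26}, and one was announced by Alp\"oge and a collaborator, see \cite[\S1.4]{Tur26}. These works are very recent and we have not checked them, so we keep the inequality as an explicit hypothesis. Granting \cite{OAI26}, our theorems are unconditional.

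\subsection*{Earlier work}

General background can be found in \cite[\S7.1]{Sil07}. For the family $(x,y)\mapsto(y,x+y^2+b)$, Ingram \cite{Ing14} proved versions of both conjectures in which the constants also depend on the number of primes of bad reduction. He conjectured that the only periods over $\Q$ in this family are $1,2,3,4,6,8$. Kim, Krieger, Postolache and Szeto \cite{KKPS24} showed that a uniform bound for H\'enon maps must grow at least quadratically with $d$. As far as we know, no uniform bound was available even for Ingram's family over $\Q$, with or without Vojta's conjecture.

More is known in one variable. Looper \cite{Loo21} deduced uniform boundedness and a lower bound for canonical heights of polynomials from the $abcd$ conjecture, a consequence of Vojta's conjecture. Zhang \cite{Zha26} proved uniform boundedness for $z^d+c$, $d\ge4$, over each number field unconditionally. A regular automorphism does not extend to an endomorphism of $\PP^N$, so our problem is not a case of the Morton--Silverman conjecture.

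\subsection*{Our results}

\begin{TA}
Vojta's inequality implies the uniform boundedness conjecture for regular automorphisms, for all $N$, $d$ and $D$.
\end{TA}

\begin{TB}
Vojta's inequality implies the Lang--Silverman conjecture for automorphisms. If $N=2$, the lower bound holds for every non-periodic point.
\end{TB}

In the plane, the classification of Friedland and Milnor lets us drop regularity.

\begin{TC}
Assume Vojta's inequality. If $f$ is any polynomial automorphism of $\A^2$ of degree $d$ over a number field $K$, the periods of its periodic points in $\A^2(K)$ are bounded in terms of $d$ and $[K:\Q]$.
\end{TC}

We do not analyze the dynamics at the places of bad reduction. A sequence of counterexamples gives a family $X\to B$ of invariant subvarieties with many rational periodic points. Vojta's inequality on the fibered powers of $X$ shows that most of these points have small height with respect to $K_{X/B}$. High iterates of $f$ and $f^{-1}$ give semiample $\Q$-divisors $L$ on $X$ for which the points also have small height, and which all restrict to the same divisor on the generic fiber. Positivity of the direct images of $K_{X/B}+jL$ then produces new coordinates in which the periodic points have much smaller height. This is impossible if the coordinates were normalized to begin with. Note that even for $N=2$ we use Vojta's inequality in unbounded dimension, and that our constants are not explicit.

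The use of fibered powers to obtain uniformity is due to Caporaso, Harris and Mazur \cite{CHM97}, see also \cite{Abr97}. Our geometric tools are weak semistable reduction, due to Abramovich and Karu \cite{AK00}, and Viehweg's weak positivity theorem \cite{Vie83}. Viewing a determinant as a section on a fibered power is also Viehweg's idea, and our use of it is close in spirit to Koll\'ar's ampleness lemma \cite{Kol90}. Limits of number fields are used as by Robinson and Roquette \cite{RR75}. Descent of dynamical systems from height bounds appears, over function fields, in the work of Chatzidakis and Hrushovski \cite{CH08}.

\section{Proof of Theorem A}

\subsection*{Limits}

Fix a non-principal ultrafilter on the positive integers $\nu$. The expression ``almost all $\nu$'' refers to it, and inequalities between sequences of real numbers are meant for almost all $\nu$. Let $\Omega$ be the subfield of the ultrapower of $\Qb$ formed by the classes of sequences of bounded degree. It is algebraically closed and contains $\Qb$.

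A variety, morphism or point over $\Omega$ is represented by a sequence of objects over number fields of bounded degree, which we denote by an index $\nu$. Conversely, a sequence of polynomials of bounded degree over number fields of bounded degree has a limit over $\Omega$. By \L o\'s's theorem, a constructible condition holds for the limit if and only if it holds for almost all $\nu$.

A \emph{scale} is a sequence $t=(t_\nu)$ of real numbers tending to infinity along the ultrafilter. We write $u\le o(t)$ if $u\le\varepsilon t$ for every $\varepsilon>0$. Given a scale, put
\[\Omega_1=\{a\in\Omega\mid h(a)=O(t)\},\qquad\Omega_0=\{a\in\Omega\mid h(a)\le o(t)\}.\]
The usual bounds for heights of sums, products and roots of polynomials show that $\Qb\subset\Omega_0\subset\Omega_1$ are algebraically closed fields.

\begin{definition*}
A set $S\subset\A^s(\Omega)$ is \emph{admissible} if there are number fields $K_\nu$ of bounded degree and subsets $S_\nu\subset\A^s(K_\nu)$ such that $S$ consists of the classes of the sequences with $x_\nu\in S_\nu$ for almost all $\nu$.
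\end{definition*}

We may always enlarge the $K_\nu$ so that finitely many given objects over $\Omega$ are defined over them.

\begin{lemma}\label{generic}
Let $Y\subset\A^s_\Omega$ be a closed subvariety and $k\subset\Omega$ a subfield.
\begin{enumerate}
\item If $k$ is countable, $Y$ is defined over $k$ and $S\subset Y$ is admissible and dense, then the points of $S$ which are generic over $k$ are dense.
\item If $T\subset Y\cap k^s$ is dense, then $Y$ is defined over $k$, and so is every morphism $Y\to\A^s$ sending $T$ into $k^s$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), it suffices to find a point of $S$ outside the zeros of countably many polynomials $P_1,P_2,\dots$, none of which vanishes identically on $Y$. For each $l$ and almost all $\nu$, some point of $S_\nu$ is not a zero of any of $P_{1,\nu},\dots,P_{l,\nu}$. Choose $x_\nu\in S_\nu$ achieving this with the largest possible $l\le\nu$. For (2), apply $k$-linear maps $\Omega\to k$ to the coefficients of the polynomials involved.
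\end{proof}

Let $Z$ be a normal projective variety over $\Qb$. For a $\Q$-Cartier divisor $E$ and $z\in Z(\Omega)$, the height $h_E(z)$ is a sequence, defined up to $O(1)$. It is $O(t)$ if $z\in Z(\Omega_1)$. Suppose that $z\in Z(\Omega_1)$ is generic over $\Qb$. Then $h_E(z)\ge O(1)$ for effective $E$, and this has two consequences.
\begin{itemize}
\item[(H1)] If $E$ is pseudo-effective, then $-h_E(z)\le o(t)$. Indeed, $E+\varepsilon A$ is big for $A$ ample and $\varepsilon>0$.
\item[(H2)] If $u$ is a rational function with $\dv u=E_1-E_2$, where $E_1,E_2$ are effective and $\Q$-Cartier, then $h(u(z))\le h_{E_1}(z)+O(1)$. Indeed, on a model where $u$ is a morphism, its divisor of zeros is at most the pullback of $E_1$.
\end{itemize}

\subsection*{Fibered powers}

By \cite[Theorem 0.3]{AK00}, a surjective morphism of projective varieties over $\Qb$ with geometrically integral generic fiber becomes \emph{weakly semistable} after an alteration of the base and a modification of the main component of the pullback. A weakly semistable morphism $\pi\colon X\to B$ is flat and toroidal with reduced fibers, and $B$ and the generic fiber are smooth. Moreover $X$ is Gorenstein \cite[\S6]{AK00}.

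Write $X^l$ for the $l$-th fibered power over $B$, write $\pi$ also for its structure map, and let $E_i$ be the pullback of a divisor $E$ by the $i$-th projection. Since $X^l\to B$ is flat with reduced Gorenstein fibers and smooth generic fiber, $X^l$ is a normal Gorenstein variety. It is locally modeled on a fiber product of toric morphisms, hence is toroidal. Its singularities are therefore rational, and so canonical. We have
\[K_{X^l}=\sum_{i=1}^l(K_{X/B})_i+\pi^*K_B.\]

We use Viehweg's theorem in the following form \cite[Theorem III]{Vie83}: the direct image of the relative canonical sheaf under a surjective morphism of smooth projective varieties is weakly positive. In particular, each of its direct summands has pseudo-effective determinant.

\begin{lemma}\label{det}
Let $\pi\colon X\to B$ be weakly semistable with generic fiber $F$. Let $L$ be a semiample $\Q$-Cartier divisor on $X$ such that $L|_F$ has integer coefficients. Let $w_1,\dots,w_r$, $r\ge1$, be a basis of $H^0(F,K_F+L|_F)$, and view
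\[\delta(x_1,\dots,x_r)=\det\big(w_a(x_i)\big)\]
as a rational section of $\omega_{X^r/B}$. Then there is a pseudo-effective $\Q$-divisor $\Lambda$ on $B$ such that
\[\Theta=\dv\delta+\sum_{i=1}^rL_i-\pi^*\Lambda\]
is effective.
\end{lemma}
\begin{proof}
Choose $e\ge2$ such that $eL$ is Cartier and base point free. The vertical components of $L$ lie over finitely many prime divisors of $B$. Extracting the $e$-th root of a function with order one along each of them, we get an alteration $\tau\colon B'\to B$ with $B'$ smooth and projective. It is finite over an open set $B^\circ$ whose complement has codimension at least $2$.

Let $\pi'\colon X'\to B'$ be the base change and $L'$ the pullback of $L$. As above, the fibered powers of $X'$ are normal. Over $B^\circ$, the divisor $L'$ has integer coefficients. Indeed, the fibers are reduced, so the ramification index of $X'\to X$ along a vertical prime divisor equals that of $\tau$ along its image.

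Let $\rho\colon X''\to X'$ be a log resolution of $L'$, put $M=\lceil\rho^*L'\rceil$, and let $\mathcal E$ be the direct image of $\omega_{X''/B'}(M)$ on $B'$. The $w_a$ form a basis of its generic fiber. The sum of $e(M-\rho^*L')$ and a general member of $|e\rho^*L'|$ is a divisor in $|eM|$ with simple normal crossings support and coefficients less than $e$. Hence $\omega_{X''}(M)$ is a direct summand of the direct image of the canonical sheaf of a resolution of the associated cyclic cover \cite[\S3]{EV92}. By Viehweg's theorem, the divisor $\Lambda'$ of the rational section $w_1\wedge\dots\wedge w_r$ of $\det\mathcal E$ is pseudo-effective.

Let $Q\subset B'$ be a prime divisor meeting $\tau^{-1}(B^\circ)$, and let $u_1,\dots,u_r$ be a basis of $\mathcal E$ at its generic point. Over that point we have $\dv u_a+L'\ge0$ on $X'$, because $L'$ is integral there. Also $\delta=g\det(u_a(x_i))$, where $g$ is a local equation of $\Lambda'$. Thus $\dv\delta+\sum_iL'_i-\pi'^*\Lambda'$ is effective over $B^\circ$. Push it forward to $X^r$ and divide by $\deg\tau$. Since $\pi$ is flat, no divisor of $X^r$ lies over $B\setminus B^\circ$, and we obtain the claim with $\Lambda=\tau_*\Lambda'/\deg\tau$.
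\end{proof}

Let $k\subset\Omega_1$ be an algebraically closed field of finite transcendence degree over $\Q$, and $Y\subset\A^s_k$ a closed subvariety of positive dimension. A \emph{model} of $Y$ is a weakly semistable morphism $X\to B$ over $\Qb$, together with an embedding $\Qb(B)\subset k$ and an open immersion of a dense open set $U\subset Y$ into $F_k$, where $F$ is the generic fiber. The embedding is a point $b\in B(k)$, generic over $\Qb$. Each $x\in U(\Omega)$ gives a point of $X(\Omega)$ above $b$. Points $x_1,\dots,x_l$ which are generic and independent over $k$ give a point of $X^l$ which is generic over $\Qb$.

The next lemma is the only place where Vojta's inequality is used.

\begin{lemma}\label{vojta}
Assume Vojta's inequality. Let $X\to B$ be a model of $Y$, let $C$ be a constant, and let $S\subset Y(\Omega)$ be an admissible set with $h(x)\le Ct$ for all $x\in S$. There is a countable field $k'$, with $k\subset k'\subset\Omega$, such that
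\[h_{K_{X/B}}(x)\le o(t)\]
for every $x\in S$ which is generic over $k'$.
\end{lemma}
\begin{proof}
Fix a height function for $K_{X/B}$. For $\varepsilon>0$, the set $S_\varepsilon$ of points $x\in S\cap U$ with $h_{K_{X/B}}(x)>\varepsilon t$ is admissible. It is enough to show that it is not dense, since we can then take for $k'$ a field of definition of the closures of $S_1,S_{1/2},S_{1/3},\dots$

Suppose that $S_\varepsilon$ is dense, and let $l\ge1$. By Lemma \ref{generic}, it contains points $x_1,\dots,x_l$ which are generic and independent over $k$. Fix a number field $k_1$ over which $X\to B$ is defined, and a resolution $Z\to X^l$ over $k_1$. The $x_i$ define a generic point $z\in Z(\Omega_1)$. Since $X^l$ has canonical singularities,
\[h_{K_Z}(z)\ge l\varepsilon t+h_{K_B}(b)+O(1).\]

The field $k_1(z_\nu)$ is contained in the field generated by the coordinates of the $x_{i,\nu}$ and by the $\nu$-th terms of finitely many elements of $k$ which depend only on the model. The coordinates of the $x_{i,\nu}$ all lie in $K_\nu$, so at most $[K_\nu:\Q]$ of them are needed as generators. Thus $k_1(z_\nu)$ lies in a field generated by boundedly many numbers of bounded degree and of height $O(t)$, and all these bounds are independent of $l$. It follows that $\log|\operatorname{disc}k_1(z_\nu)|\le C_1t_\nu$, with $C_1$ independent of $l$.

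Choose an ample divisor $A$ on $Z$ and $\varepsilon'>0$ with $\varepsilon'h_A(z)\le t$, and apply Vojta's inequality with $\varepsilon'$. Since $z$ is generic, almost all $z_\nu$ avoid the exceptional set. We get
\[l\varepsilon t+h_{K_B}(b)\le(C_1+1)t+O(1).\]
As $h_{K_B}(b)=O(t)$ and $t$ tends to infinity, this is false for large $l$.
\end{proof}

\subsection*{Regular systems}

Periodic points may accumulate on an invariant subvariety, so we need a notion of regularity which passes to subvarieties.

\begin{definition*}
Let $Y\subset\A^s_\Omega$ be a closed subvariety of positive dimension, $\bar Y\subset\PP^s$ its closure, and $H$ the hyperplane section of $\bar Y$ at infinity. Let $f$ be an automorphism of $Y$. We call $(Y,f)$ a \emph{regular system} if the following hold.
\begin{enumerate}
\item The variety $\bar Y$ is normal, and $1$ and the $s$ coordinates form a basis of $H^0(\bar Y,H)$.
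\item There are integers $\alpha,\beta\ge1$ and $n\ge2$ such that, for each $m\ge1$, the function $1$ and the coordinates of
\[g_m=(f^{\alpha m},f^{-\beta m})\colon Y\to\A^{2s}\]
are sections of $\cO_{\bar Y}(n^mH)$ and generate this sheaf.
\end{enumerate}
\end{definition*}

These conditions are invariant under affine changes of coordinates.

\begin{lemma}\label{system}
Let $f$ be a regular automorphism of $\A^N_\Omega$. Then $(\A^N,f)$ is a regular system. If $Y_0\subset\A^N$ is a closed subvariety of positive dimension with $f(Y_0)=Y_0$, then its normalization $Y$ has an affine embedding for which $(Y,f)$ is a regular system.
\end{lemma}
\begin{proof}
By a theorem of Sibony \cite{Sib99}, see \cite[Theorem 7.10]{Sil07}, the map $f^{\pm m}$ has degree $d_\pm^m$ and the same indeterminacy locus as $f^{\pm1}$, and $d_+^\alpha=d_-^\beta$ for some $\alpha,\beta\ge1$. This gives the first claim with $n=d_+^\alpha$.

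For the second, let $\bar Y$ be the normalization of the closure of $Y_0$ in $\PP^N$, and $H_0$ the pullback of the hyperplane at infinity. Choose $q$ such that $H=qH_0$ is very ample, and embed $Y=\bar Y\setminus H$ using a basis of $V=H^0(\bar Y,H)$ which starts with $1$. Functions $u_i$ are generating sections of $\cO(E)$ if and only if $\min_iw(u_i)=-w(E)$ for all divisorial valuations $w$ of $\Omega(Y)$. Given $w$, define $w_+(u)=w(u\circ f^{\alpha m})$ and $w_-(u)=w(u\circ f^{-\beta m})$. The first claim, restricted to $\bar Y$, says that $\max\{w_+(H_0),w_-(H_0)\}=n^mw(H_0)$. Since $V$ generates $\cO(H)$, we get
\[\min_{v\in V}\min\{w_+(v),w_-(v)\}=-\max\{w_+(H),w_-(H)\}=-n^mw(H),\]
which is condition (2).
\end{proof}

For a place $v$ of a number field and a tuple $z$, put $\lambda_v(z)=\log\max_i\{1,|z_i|_v\}$. Sums over places carry the usual weights, so that $h=\sum_v\lambda_v$.

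\begin{lemma}\label{local}
Let $(Y,f)$ be a regular system defined over a subfield $k\subset\Omega$, and let $m\ge1$. There is a finite tuple $\gamma$ in $k$ with the following property. For almost all $\nu$, if $K_\nu$ is a number field over which $Y_\nu,f_\nu,\gamma_\nu$ are defined, there are $c_v\ge0$ with $\sum_vc_v\le h(\gamma_\nu)+O(1)$ such that
\[n^m\lambda_v(z)\le\max\{\lambda_v(f_\nu^{\alpha m}z),\lambda_v(f_\nu^{-\beta m}z)\}+c_v\]
for all $z\in Y_\nu(K_\nu)$ and all places $v$ of $K_\nu$.
\end{lemma}
\begin{proof}
The morphism $(1:g_m)\colon\bar Y\to\PP^{2s}$ is finite, so the section ring of $n^mH$ is integral over the graded subring generated by its components. Hence the $n^m$-th power $u$ of each coordinate satisfies an equation
\[u^e+P_1(g_m)u^{e-1}+\dots+P_e(g_m)=0,\]
where $P_i$ is a polynomial over $k$ of degree at most $i$. Let $\gamma$ be the tuple of all the coefficients. The usual bound for the roots of a monic polynomial gives the claim, with $c_v=\lambda_v(\gamma_\nu)$ at finite places and $c_v=\lambda_v(\gamma_\nu)+O(1)$ at infinite ones.
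\end{proof}

We come to the main step.

\begin{lemma}\label{descent}
Assume Vojta's inequality. Let $(Y,f)$ be a regular system defined over $\Omega_1$, and $S\subset Y(\Omega)$ a dense admissible set. Suppose that there is a constant $C$ with $h(f^i(x))\le Ct$ for all $x\in S$ and $i\in\Z$. Then, after an affine change of coordinates, $Y$ and $f$ are defined over $\Omega_0$ and $S\cap\Omega_0^s$ is dense.
\end{lemma}
\begin{proof}
Let $k\subset\Omega_1$ be an algebraically closed field of finite transcendence degree over which $(Y,f)$ is defined. Put $T=S\cup f(S)$. This set is admissible and satisfies the same height bounds as $S$.

\emph{Step 1: adjoint linear systems.} Let $\cF$ be the direct image on $\bar Y$ of the canonical sheaf of a resolution. It is torsion-free of rank one and does not depend on the resolution. Fix $j\ge1$ such that $\cF(jH)$ is globally generated, and put
\[V=H^0(\bar Y,H),\qquad W=H^0(\bar Y,\cF(jH)),\qquad W'=H^0(\bar Y,\cF((j+1)H)),\]
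with sections taken over $\Omega$. Let $r\le r'$ be the dimensions of $W\subset W'$. We have
\begin{equation}\label{mult}
V=\{v\in\Omega(Y)\mid vW\subset W'\}.
\end{equation}
Indeed, if $vW\subset W'$ and $u$ is a local equation of $H$, then $uv\cF\subset\cF$ locally, so $uv$ is regular because $\bar Y$ is normal. The other inclusion is clear.

\emph{Step 2: models.} For each $m\ge1$, spread out the graph of $(1:g_m)\colon\bar Y\to\PP^{2s}$ over a projective $\Qb$-variety with function field contained in $k$, and apply weak semistable reduction. Since $k$ is algebraically closed, we get a model $X_m\to B_m$ of $Y$. Its generic fiber becomes a resolution of $\bar Y$ over $k$, and $g_m$ extends to a morphism $X_m\to\PP^{2s}$.

Let $L^{(m)}$ be $n^{-m}$ times the pullback of the hyperplane at infinity. It is effective and semiample, and on the generic fiber it is the pullback of $H$. For generic $x\in T$ we have
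\begin{equation}\label{smallL}
h_{L^{(m)}}(x)=n^{-m}h(g_m(x))+O(1)\le2Cn^{-m}t+O(1).
\end{equation}
By Lemma \ref{vojta}, applied to each model, there is a countable field $k'\supset k$ such that
\begin{equation}\label{smallK}
h_{K_{X_m/B_m}}(x)\le o(t)
\end{equation}
for every $m$ and every $x\in T$ generic over $k'$.

\emph{Step 3: functions with small values.} Choose $y,y_1,\dots,y_{r'}\in T$ generic and independent over $k'$. Let $k''$ be the field which they generate over $k'$, and let $T_0$ be the set of points of $T$ which are generic over $k''$. By Lemma \ref{generic}, $S_0=S\cap T_0$ is dense. Also $f(S_0)\subset T_0$, because $f$ is defined over $k$.

Let $\delta,\delta'$ be the determinants formed from bases of $W,W'$ defined over $k$. For $a\le r$ and $c\le r'$, put
\[e_a(x)=\delta(y_1,\dots,x,\dots,y_r),\qquad e'_c(x)=\delta'(y_1,\dots,x,\dots,y_{r'}),\]
where $x$ replaces $y_a$ and $y_c$ respectively. After trivializing the canonical sheaf at the $y_i$, the $e_a$ form a basis of $W$ and the $e'_c$ a basis of $W'$. Consider
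\[\varphi_{ac}(x)=\frac{e'_c(x)\,e_a(y)}{e'_c(y)\,e_a(x)}.\]
This is a rational function of $(x,y,y_1,\dots,y_{r'})$ which does not depend on the chosen bases or trivializations. We claim that
\begin{equation}\label{claim}
\varphi_{ac}(x)\in\Omega_0\quad\text{for all }x\in T_0.
\end{equation}

Fix $m$ and drop it from the notation for the model. Lemma \ref{det}, applied to $jL$ and $(j+1)L$, gives effective divisors $\Theta$ on $X^r$ and $\Theta'$ on $X^{r'}$, with
\[\Theta\sim_\Q\sum_{i=1}^r(K_{X/B}+jL)_i-\pi^*\Lambda\]
for a pseudo-effective $\Lambda$, and similarly for $\Theta'$. On $X^{r'+2}$, let $\Theta_x,\Theta_y,\Theta'_x,\Theta'_y$ be their pullbacks by the projections which define $e_a(x),e_a(y),e'_c(x),e'_c(y)$. Let $L_x,L_y$ be the pullbacks of $L$ from the factors $x,y$. The contributions of the base and of the $y_i$ cancel, so
\[\dv\varphi_{ac}=(\Theta'_x+\Theta_y+L_y)-(\Theta'_y+\Theta_x+L_x).\]
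For $x\in T_0$, the point $z=(x,y,y_1,\dots,y_{r'})$ of $X^{r'+2}(\Omega_1)$ is generic over $\Qb$. By (H2), followed by (H1), \eqref{smallL} and \eqref{smallK}, we get
\[h(\varphi_{ac}(x))\le h_{\Theta'_x+\Theta_y+L_y}(z)+O(1)\le2C\big((j+1)r'+jr+1\big)n^{-m}t+o(t).\]
Neither the left side nor $C,j,r,r'$ depend on $m$. This proves \eqref{claim}.

\emph{Step 4: new coordinates.} After rescaling the two bases we have $\varphi_{ac}=e'_c/e_a$. Consider the matrices $(\xi_{ac})$ over $\Omega$ for which the function $\sum_c\xi_{ac}\varphi_{ac}$ is independent of $a$. By \eqref{mult}, the functions obtained in this way are exactly the elements of $V$. The condition on $(\xi_{ac})$ can be tested on the dense set $T_0$. By \eqref{claim}, it is therefore a linear system with coefficients in $\Omega_0$, and its solution space has a basis over $\Omega_0$. Hence $V$ is spanned by functions which take values in $\Omega_0$ on $T_0$.

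Choose a basis $1,v_1,\dots,v_s$ of $V$ consisting of such functions, and use the $v_i$ as coordinates. Then $S_0$ and $f(S_0)$ lie in $\Omega_0^s$, and we conclude by Lemma \ref{generic}(2).
\end{proof}

\subsection*{Conclusion}

Suppose that Vojta's inequality holds and that the uniform boundedness conjecture fails for some $N,d,D$. Then there are regular automorphisms $f_\nu$ of degree $d$ over fields $K_\nu$ of degree at most $D$, and finite sets $P_\nu\subset\A^N(K_\nu)$ with $f_\nu(P_\nu)=P_\nu$ and $|P_\nu|\ge\nu$. The inverses have degree at most $d^{N-1}$, so the limit $f$ is a regular automorphism over $\Omega$. The admissible set $P$ defined by the $P_\nu$ is infinite, and $f$ permutes the components of its closure. Let $Y_0$ be a component of positive dimension. Replacing $f$ by an iterate, which is again regular, we may assume that $f(Y_0)=Y_0$.

Let $(Y,f)$, with $Y\subset\A^s$, be the regular system given by Lemma \ref{system}. The points of $P$ in the smooth locus of $Y_0$ lift to a dense admissible set $S\subset Y$. It is represented by finite sets $S_\nu\subset Y_\nu$ which are permuted by $f_\nu$. Since $S$ affinely spans $\A^s$, we may choose the coordinates so that $S$ contains the origin and the $s$ unit vectors. Put
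\[t_\nu=\max_{z\in S_\nu}h(z).\]
As $|S_\nu|$ tends to infinity, Northcott's theorem shows that $t$ is a scale. By Lemma \ref{generic}(2), $(Y,f)$ is defined over $\Omega_1$. So Lemma \ref{descent} applies with $C=1$.

Let $h'$ be the height in the new coordinates, in which $(Y,f)$ is defined over $\Omega_0$. Apply Lemma \ref{local} with $m=2$ and sum over the places. If $z_\nu\in S_\nu$ maximizes $h'$, we obtain
\[4h'(z)\le n^2h'(z)\le h'(f^{2\alpha}z)+h'(f^{-2\beta}z)+o(t)\le2h'(z)+o(t).\]
Thus \emph{every} point of $S$ has its new coordinates in $\Omega_0$. This applies to the old origin and unit vectors, so the change of coordinates is defined over $\Omega_0$. Hence the old coordinates of every point of $S$ lie in $\Omega_0$ too. But $S$ contains a point of height $t$. This contradiction proves Theorem A.

\section{Proof of Theorem B}

Suppose that the lower bound fails for some $N,d,D$. Then there are regular automorphisms $f_\nu$ of degree $d$ over fields $K_\nu$ of degree at most $D$, and points $x_\nu\in\A^N(K_\nu)$ with dense orbit, such that
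\[\hat h_{f_\nu}(x_\nu)\le t_\nu/\nu,\qquad t_\nu=\max\{1,h_{\min}(f_\nu/K_\nu)\}.\]
Canonical heights are invariant under affine conjugation, so we may assume that $h(f_\nu)=h_{\min}(f_\nu/K_\nu)$. Let $f$ be the limit of the $f_\nu$, and put $d_\pm=\deg f^{\pm1}\ge2$. We need a uniform version of a comparison due to Kawaguchi \cite{Kaw13}.

\begin{lemma}\label{compare}
There is a constant $C$ such that, for almost all $\nu$, we have $h(z)\le\hat h_{f_\nu}(z)+Ct_\nu$ for all $z\in\A^N(K_\nu)$.
\end{lemma}
\begin{proof}
We drop the index $\nu$. The triangle inequality gives $\lambda_v(f^{\pm1}z)\le d_\pm\lambda_v(z)+c_v$, with $c_v\ge0$ and $\sum_vc_v=O(t)$. In particular $\lambda_v(f^\alpha z)\le d_+^{\alpha-1}(\lambda_v(fz)+c_v)$, and similarly for $f^{-\beta}$. Now apply Lemma \ref{local} with $m=1$ over the field generated by the coefficients of $f$, whose elements have height $O(t)$. After enlarging the $c_v$, still with $\sum_vc_v=O(t)$, we find that every $z$ satisfies one of the inequalities
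\[(+)\quad\lambda_v(fz)\ge d_+\lambda_v(z)-c_v,\qquad(-)\quad\lambda_v(f^{-1}z)\ge d_-\lambda_v(z)-c_v.\]

Suppose that $\lambda_v(z)>c_v$ and that $z$ satisfies $(+)$. Then $\lambda_v(fz)>\lambda_v(z)$, so $fz$ cannot satisfy $(-)$ and must satisfy $(+)$. By induction, $\lambda_v(f^mz)-c_v\ge d_+^m(\lambda_v(z)-c_v)$ for all $m\ge0$. The case $(-)$ is symmetric. In every case,
\[\lambda_v(z)\le c_v+d_+^{-m}\lambda_v(f^mz)+d_-^{-m}\lambda_v(f^{-m}z).\]
Sum over $v$ and let $m$ tend to infinity.
\end{proof}

Applying $f_\nu^{\pm1}$ multiplies the canonical height by at most $\max\{d_+,d_-\}$. So there are integers $J_\nu\to\infty$ such that $\hat h_{f_\nu}(f_\nu^ix_\nu)\le t_\nu$ for $|i|\le2J_\nu$. By Lemma \ref{compare}, these points have height at most $(C+1)t_\nu$. They are distinct, so Northcott's theorem shows that $t$ is a scale.

Let $S$ be the admissible set given by $S_\nu=\{f_\nu^i(x_\nu)\mid|i|\le J_\nu\}$. It contains the orbit of the limit point $x$. The closure of this orbit is invariant under $f$. If it were a proper subset of $\A^N$, almost every $x_\nu$ would lie in a proper invariant closed subset, contrary to our assumption. Hence $S$ is dense, and Lemma \ref{descent} applies to $(\A^N,f)$ and $S$.

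In the new coordinates, $f$ is defined over $\Omega_0$ and $S$ contains $N+1$ affinely independent points of $\Omega_0^N$. Let $\tilde f$ be the expression of $f$ in the affine frame formed by these points. Then $\tilde f$ is defined over $\Omega_0$. On the other hand, the points of the frame are $K_\nu$-rational in the original coordinates, so $\tilde f_\nu$ is conjugate to $f_\nu$ over $K_\nu$. Thus $t\le h(\tilde f)\le o(t)$, a contradiction.

Finally, let $N=2$. If an infinite orbit is not dense, some iterate of $f$ preserves an irreducible curve. It then acts on the smooth projective model of the curve by an automorphism, so the coordinates of its iterates have bounded degree there. This contradicts Lemma \ref{system}. Hence every non-periodic point has dense orbit, and Theorem B is proved.

\section{Proof of Theorem C}

Suppose that automorphisms $f_\nu$ of $\A^2$ of degree $d$, over fields $K_\nu$ of bounded degree, have $K_\nu$-rational periodic points of exact period at least $\nu$. The field $\Omega$ is algebraically closed with the cardinality of the continuum, hence isomorphic to $\mathbb C$. By Friedland and Milnor \cite{FM89}, the limit $f$ is conjugate, by a polynomial automorphism, either to a composition of H\'enon maps or to a map
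\[(x,y)\mapsto(ax+p(y),\,by+c).\]
After enlarging the $K_\nu$ by extensions of bounded degree and conjugating, we may assume that almost all $f_\nu$ have one of these forms, with bounded degree.

The first case contradicts Theorem A. For the second, note that the period of a periodic point of an affine map of the line over $K_\nu$ is $1$ or the order of a root of unity in $K_\nu$, and so is bounded. Thus the second coordinate of a periodic point has bounded period $e$. The map $f_\nu^e$ acts affinely on the corresponding horizontal line, so the period of the point is bounded as well. This contradiction proves Theorem C.

\end{document}
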